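\documentclass[10pt]{article}

\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Capa}{\operatorname{Cap}}
\newcommand{\J}{\mathscr{J}}
\newcommand{\G}{\mathscr{G}}
\newcommand{\E}{\mathscr{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Sur}{\mathcal{S}}
\newcommand{\Ao}{A^\circ}
\newcommand{\At}{\widetilde A}
\newcommand{\Ht}{\widetilde H}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\title{Spherical shells minimize the Yukawa liquid drop energy in $\R^3$
beyond the critical coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
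\maketitle

\begin{abstract}
We study the perimeter in $\R^3$ perturbed by a repulsive interaction of strength $t$
whose potential solves $\phi-\Delta\phi=\chi_E$. At large scales this energy behaves
like $(1-t/2)$ times the perimeter when $t<2$. We determine its global minimizers, for
all large volumes, when $t$ is slightly larger than $2$. Minimizers always exist. They
are balls up to a critical volume of order $|\ln(t-2)|/(t-2)$. Above this volume they
are exactly spherical shells, whose thickness stays bounded while their radius tends to
infinity. No symmetry or topology is imposed on the competitors.
\end{abstract}
\medskip

\noindent{\bf Keywords:} Nonlocal perimeters, Liquid drop model, Yukawa potential,
Vesicles, Willmore energy.
\medskip

49Q10, 49Q20, 53A05

\section{Introduction}
For a set $E\subset\R^3$ of finite volume, let $\phi^\eps_E$ be the bounded solution of
$\phi-\eps^2\Delta\phi=\chi_E$. We are interested in the sets of given volume which minimize
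$$
\G_\eps(E)=P(E)-t\J_\eps(E),\qquad \J_\eps(E)=\eps^{-1}\int\chi_E(1-\phi_E^\eps)\,dx,
$$
where $P$ is the perimeter and $t>0$. Energies of this type were studied by Mellet and Wu
\cite{MW1,MW2} in connection with a model of cell motility. They prove in \cite{MW2} (in
a bounded domain with Neumann conditions) that $\G_\eps$ $\Gamma$-converges to
$(1-\frac t2)P$ when $t<2$. For $t>2$ the effective surface tension is negative, so that a
drop gains energy by creating interface. The purpose of this paper is to find the shape
that it then takes.

Since $\G_\eps(E)=\eps^2\G_1(E/\eps)$, we can take $\eps=1$ and consider large volumes. We
drop the index $\eps$ and write
\begin{equation}\label{eq:G}
\G(E)=P(E)+t\int_E\int_EK(x-y)\,dx\,dy-t|E|,\qquad K(x)=\frac{e^{-|x|}}{4\pi|x|}.
\end{equation}
Up to the last term, which is fixed by the constraint, this is Gamow's liquid drop energy
with a screened (Yukawa) repulsion.
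\medskip

In the regimes where the minimizers of such energies are known in $\R^3$, they are balls.
With the Coulomb kernel, small drops are round and large drops split \cite{KM,LO}, and
Chodosh and Gianocca \cite{CG} recently proved that nothing else happens. With integrable
kernels and subcritical coupling ($t<2$ in our setting), large minimizers exist and are
balls \cite{Pegon,MP,GMP}. We refer to \cite{BDT} for existence results and for the
stability of the ball in the Yukawa model.

Screening can nevertheless produce other shapes. By comparing balls with long cylinders,
Bronsard, Merlet and Pegon \cite{BMP} showed that \eqref{eq:G} has minimizers which are
not balls for some values of the parameters. This argument does not identify them. In the
plane, Muratov, Novaga and Simon \cite{MNS} derived Euler's elastica energy in a joint
limit of large volume and nearly critical coupling, and found that the limiting problem is
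solved by disks or annuli. For problems posed in a box, periodic lamellae have been shown
to be optimal by Daneri and Runa \cite{DR} for some power law kernels and by Reggiani
\cite{Reg} for the Coulomb and Yukawa kernels.
\medskip

We prove that when $t$ is slightly larger than $2$, a large drop neither stays round nor
splits. It spreads into a membrane of a preferred thickness, and this membrane closes up
into an exactly round vesicle. To our knowledge, this is the first exact identification of
a global minimizer other than the ball in a three-dimensional liquid drop model. The
spontaneous formation of closed membranes is also the subject of the work of Peletier and
R\"oger \cite{PR} on a different model, for which the bending energy is derived in the
plane (see \cite{LPR} for partial results in $\R^3$).

\paragraph{Outline of the rest of the paper}
The results are stated in Section \ref{sec:main}. Section \ref{sec:pre} collects the
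properties of minimizers and of surfaces that we need, together with a formula for the
energy (Proposition \ref{prop:alt}) on which the whole proof is based. The two main
estimates are proved in Sections \ref{sec:layer} and \ref{sec:faces}. We use them in
Section \ref{sec:top} to find the topology of the minimizers, and again in Section
\ref{sec:proof} to find their exact shape.

\section{Main results of the paper}\label{sec:main}

\subsection{The transition from balls to shells}
For $t>2$ we define $\eta$, $d>0$ and $\lambda$ by
\begin{equation}\label{eq:d}
\eta=1-\frac2t,\qquad (1+d)e^{-d}=\eta,\qquad \lambda=2e^{-d}.
\end{equation}
The number $d$ is the thickness of the infinite slab with the least energy per unit
volume, and $d\sim|\ln(t-2)|$ as $t\to2$. By a \emph{shell} we mean a set
$B_{R_1}\setminus\overline{B}_{R_2}$ bounded by two concentric spheres. We prove:

\begin{theorem}\label{thm:main}
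There exist $t_0>2$ and $m_0>0$ such that for every $t\in(2,t_0)$ there is a volume
$m_*(t)>m_0$ with the following properties. For every $m\geq m_0$, the functional $\G$
attains its minimum among the subsets of $\R^3$ of volume $m$, and up to translations and
null sets:
\begin{itemize}
\item[(i)] If $m<m_*(t)$, the only minimizer is the ball.
\item[(ii)] If $m>m_*(t)$, the only minimizer is a shell $S_m$.
\item[(iii)] If $m=m_*(t)$, there are exactly two minimizers, the ball and a shell $S_m$.
\end{itemize}
Furthermore $m_*(t)\sim 4\pi\frac{|\ln(t-2)|}{t-2}$ as $t\to2$, and the shell $S_m$
satisfies
$$
R_1-R_2=d+O(d^4/m),\qquad \G(S_m)=-te^{-d}m+4\pi t+O(d^3e^{-d}).
$$
\end{theorem}

We stress that $t_0$ does not depend on $m$. We can thus fix $t$ and return to the scaling
of \cite{MW2}:

\begin{corollary}
Let $t\in(2,t_0)$ and $m>0$. For all small $\eps$, the minimizer of $\G_\eps$ among the
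sets of volume $m$ is unique up to translations. It is a shell of thickness
$(d+o(1))\eps$ and of radius $(1+o(1))\sqrt{m/(4\pi d\eps)}$.
\end{corollary}

\begin{remark}
Some restriction on $t$ is necessary. When $t=3$, the best energy per unit volume of large
shells tends to $-te^{-d}\approx-0.304$, while that of the ball of radius $2.6$ is about
$-0.339$ (see \eqref{eq:ball}). Many distant balls then do better than a large shell. Our
proof uses compactness and does not give the values of $t_0$ and $m_0$. We do not discuss
the volumes $m<m_0$.
\end{remark}

\subsection{Comments about the proofs}
When $t=2$ and $\pa E$ is smooth at large scales, $\G(E)$ is formally close to the bending
energy $\frac14\int_{\pa E}(H^2+|\Ao|^2)$, where $H$ is the mean curvature and $\Ao$ is the
traceless second fundamental form. A ball thus costs $4\pi$. A closed membrane has two faces
and costs at least $8\pi$, by the inequality of Li and Yau \cite{LY}, but when $t>2$ it
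gains about $\lambda$ per unit volume. This explains why $\lambda m_*\approx4\pi$.

The difficulty is that the area of $\pa E$ is unbounded, so that no error proportional to it
can be allowed, however small the constant. In order to obtain exact shells, all errors
must in fact be quadratic in the distance to the shell.

We start from the formula of \cite{MW2} which expresses $\J$ as a Dirichlet energy. We
compare the potential of $E$ with that of a model set (a slab, a ball or a shell),
transplanted along the normals to $\pa E$. Integration along normals is a classical device
\cite{HK}, and transport rays play a similar role in \cite{PR}. This yields an
exact identity, made of integrals of $1$, $H$ and the Gauss curvature, of terms which
measure the length of the normals, and of the squared $H^1$ norm of the error $z$ on the
potential. The Euler--Lagrange equation identifies the trace of $z$ with the mean
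curvature, and we deduce that this norm contains the bending energy with its sharp constant
(Proposition \ref{prop:layer}). The term which is linear in $H$ is too large to be
absorbed, but it cancels between the two faces of the membrane (Proposition
\ref{prop:faces}).

With the slab as a model, these estimates show that $\pa E$ consists of one or two nearly
umbilical spheres. With the ball or the shell as a model, they give a lower bound in terms
of $\frac34\int|\Ao|^2$, and the remaining errors are absorbed thanks to the rigidity
theorem of De Lellis and M\"uller \cite{DM}.

\section{Preliminaries and notations}\label{sec:pre}
It will be convenient to work with
$$
\E(E)=\frac2t\,\G(E)=(1-\eta)P(E)-2\J(E),\qquad U=1-\phi_E .
$$
We argue along an arbitrary sequence of parameters such that $t\to2^+$ and $m\to\infty$,
with no relation between the two, and $o(1)$ refers to this sequence. We write
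$a\lesssim b$ or $a=O(b)$ for bounds with constants independent of $t$ and $m$, valid far
enough in the sequence.

\subsection{Balls and shells}
For the ball $B_R$ we have $U=(1+R)e^{-R}\frac{\sinh r}{r}$ when $r=|x|<R$, and
$U=1-(R\cosh R-\sinh R)\frac{e^{-r}}r$ when $r>R$. This gives
\begin{equation}\label{eq:ball}
\E(B_R)=4\pi\left[1-(1+R)^2e^{-2R}\right]-4\pi\eta R^2 .
\end{equation}
If $\overline C_2\subset C_1$ are smooth open sets, then
\begin{equation}\label{eq:nested}
\E(C_1\setminus \overline C_2)=\E(C_1)+\E(C_2)+4\int_{C_2}(1-\phi_{C_1})\,dx .
\end{equation}
We denote by $B^m$ the ball of volume $m$.

\begin{lemma}\label{lem:shell}
Let $t$ be close to $2$ and $\lambda m\geq1$. Among the shells of volume $m$ and thickness
$\ell\in[d-1,d+1]$ there is exactly one of least energy, denoted by $S_m$. It satisfies
$\ell=d+O(d^4/m)$ and $\E(S_m)=8\pi-\lambda m+O(d^3e^{-d})$. The function
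$m\mapsto\E(B^m)-\E(S_m)$ is strictly increasing and vanishes at a volume
$m_*=(4\pi+o(1))/\lambda$.
\end{lemma}
\begin{proof}
The shell with radii $\rho\pm\ell/2$ has volume $m=4\pi\rho^2\ell+\pi\ell^3/3$, so
$\rho^2\gtrsim e^d/d$. By \eqref{eq:ball} and \eqref{eq:nested}, its energy is
$$
8\pi-8\pi\eta\Big(\rho^2+\frac{\ell^2}4\Big)
+8\pi e^{-\ell}\Big(\rho^2-\Big(1+\frac\ell2\Big)^2\Big)+O(e^{-\rho})
=8\pi+mf(\ell)+O(d^3e^{-d}),
$$
with $f(\ell)=2(e^{-\ell}-\eta)/\ell$. The last remainder is bounded in the same way in
$C^2$ with respect to $\ell$, and its derivative in $m$ is $O(e^{-\rho})$. We have
$f(d)=-\lambda$, $f'(d)=0$ and $f''\gtrsim e^{-d}/d$ on $[d-1,d+1]$. This gives the first
assertions, as well as $\frac{d}{dm}\E(S_m)=-(1+o(1))\lambda$. Finally, \eqref{eq:ball}
shows that $\frac d{dm}\E(B^m)=o(\lambda)$, and that $\E(B^m)=4\pi+o(1)$ as long as
$\lambda m$ is bounded.
\end{proof}

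\subsection{Generalized minimizers}
A generalized set is a finite family of sets, each of which lives in its own copy of
$\R^3$. Volumes and energies are added. Since $K$ decays at infinity, the infimum of $\E$
at volume $m$ is the same for sets and for generalized sets. It is attained in the latter
class (see \cite{NP} for general kernels and \cite{KMN} for the Coulomb kernel).

From now on, \emph{$E$ is a generalized minimizer of volume $m$}. We will show that it is a
single ball or a single shell. None of the estimates depends on the number of copies of
$\R^3$. Comparison with $B^m$, and with $S_m$ if $\lambda m\geq 1$, gives $\E(E)\le4\pi$ and
\begin{equation}\label{eq:upper}
\E(E)+\lambda m\leq\min\{4\pi+\lambda m,\;8\pi\}+o(1).
\end{equation}
We write $\Sigma=\pa E$, $P=P(E)$, $\sigma$ for the area measure and $\nu$ for the outer
normal. We set $A=\na\nu$, $H=\operatorname{tr}A$ and $\Ao=A-\frac H2\mathrm{Id}$. Norms of
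functions defined on $\Sigma$ are $L^2$ norms. For $R$ large, we say that $x\in\Sigma$ is
\emph{$R$-flat} if $\Sigma\cap B_R(x)$ is connected and $|A|\leq R^{-2}$ on this set (which
is then a graph of slope $O(1/R)$).

\begin{lemma}\label{lem:reg}
(i) The surface $\Sigma$ is compact. In a ball of fixed radius around each of its points,
it is a graph with uniformly bounded $C^{3,1/2}$ norm.

(ii) For each fixed $R$, the points which are not $R$-flat have area $o(P)$.

(iii) There is a constant $\mu=o(1)$ such that
\begin{equation}\label{eq:EL}
(1-\eta)H=4U-2+\mu\qquad\mbox{on }\Sigma .
\end{equation}
In particular $|H|\le 2+o(1)$.
\end{lemma}
\begin{proof}
Since $\J(E)\leq m$, we have $P\lesssim m$. Let $F$ differ from $E$ in a small ball, with
$P(F)\leq P$. Then $|\J(F)-\J(E)|\leq|E\Delta F|$. The dilation which restores the volume
has ratio $1+O(|E\Delta F|/m)$, so it changes the energy by $O(|E\Delta F|)$. Hence
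$P\leq P(F)+C|E\Delta F|$. The regularity theory for almost minimizers of the perimeter
in $\R^3$ \cite{Maggi} shows that $\Sigma$ is compact and uniformly $C^{1,\gamma}$, with $H$
bounded. The Euler--Lagrange equation is \eqref{eq:EL}. Since $U$ is bounded in
$C^{1,1/2}$, Schauder estimates give (i).

Let $\Pi_x=\{y\,;\,(y-x)\cdot\nu(x)<0\}$. As in the proof of the bound
$|\na\phi_E|\leq\frac12$ in \cite{MW2}, the function $y\mapsto\nu(x)\cdot\na K(x-y)$ is
negative exactly on $\Pi_x$, where its integral is $-\frac12$. Since
$\J(E)=-\int_\Sigma\pa_\nu\phi_E$, we get
\begin{equation}\label{eq:pos}
\E(E)+\eta P=\int_\Sigma(1+2\pa_\nu\phi_E)\,d\sigma
=2\int_\Sigma\int_{E\Delta\Pi_x}|\nu(x)\cdot\na K(x-y)|\,dy\,d\sigma(x)\geq0 .
\end{equation}
The left hand side is $o(P)$, because $P\to\infty$. By (i) and compactness, the inner
integral is bounded below by a positive constant at the points which are not $R$-flat.
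This proves (ii). In particular there are $R$-flat points with $R\to\infty$. At such
points $H\to0$ and $U\to\frac12$, so $\mu\to0$.
\end{proof}

\subsection{Some facts about closed surfaces}
We use the normal coordinates $y=x-s\nu(x)$, so that $s>0$ inside $E$. Let
$(-\tau_-(x),\tau_+(x))$ be the interval on which $x$ is the point of $\Sigma$ nearest to
$y$. These segments cover almost every point exactly once, $\tau_\pm\gtrsim1$, and the
Jacobian is
\begin{equation}\label{eq:j}
j(x,s)=1-Hs+s^2\det A=\Big(1-\frac{Hs}2\Big)^2-\frac{s^2}2|\Ao|^2 .
\end{equation}
If $\Gamma$ is a topological sphere and $\kappa\neq0$, the Gauss--Bonnet theorem gives
\begin{equation}\label{eq:GB}
\int_\Gamma\det(A-\kappa\,\mathrm{Id})
=\kappa^2\Big(\sigma(\Gamma)-\frac{4\pi}{\kappa^2}\Big)
-\kappa\Big(\int_\Gamma H-\frac{8\pi}\kappa\Big).
\end{equation}
We need the following form of the Li--Yau inequality. For a closed surface $\Gamma$, a
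ball $B_r$ and a function $0\leq\zeta\leq1$,
\begin{equation}\label{eq:LY}
\frac14\int_\Gamma\zeta^2H^2\geq\frac{4\sigma(\Gamma\cap B_r)}{r^2}
-\frac2r\int_{\Gamma\cap B_r}|H|-\frac2r\int_\Gamma(1-\zeta^2)|H| .
\end{equation}
Following Simon \cite{Simon}, this is proved by writing
$\int\mathrm{div}_\Gamma X=\int HX\cdot\nu$ for $X=x/\max(|x|,r)^2$. The divergence is
$2/r^2$ in $B_r$ and $2(X\cdot\nu)^2$ outside, where $HX\cdot\nu-2(X\cdot\nu)^2$ is bounded
above both by $H^2/8$ and by $|H|/r$.

We also recall:
\begin{theorem}[\cite{DM,RS}]\label{thm:DM}
Let $C\subset\R^3$ be a bounded domain whose boundary $\Gamma$ is a $C^2$ topological
sphere of area $4\pi R^2$. If $\|\Ao\|$ is less than a universal constant, then
$$
\|A-R^{-1}\mathrm{Id}\|\lesssim\|\Ao\|,\qquad 0\leq |B_R|-|C|\lesssim R^3\|\Ao\|^2 .
$$
\end{theorem}
The first bound is due to De Lellis and M\"uller. The second one is the control of the
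isoperimetric deficit by the Willmore deficit
$\frac14\int H^2-4\pi=\frac12\|\Ao\|^2$, due to R\"oger and Sch\"atzle.

\subsection{Alternative formula for the energy}
We use three models: the slab of thickness $d$, a ball $B_R$ with $R\to\infty$, and the
shell $S_m=B_{R_1}\setminus\overline B_{R_2}$. Each boundary component of a model has a
signed curvature $\kappa$. It is $0$ for the slab, $1/R$ for the ball, and $\kappa_1=1/R_1$
or $\kappa_2=-1/R_2$ for the shell.

We write the function $U$ of the model, at signed distance $s$ from this component, as
$$
\chi_{\{s<0\}}+g(s),\qquad s\in I=(s_-,c).
$$
Here $c$ is the distance to the set where $U$ is minimal, while $s_-=-R_2$ for the inner
sphere of the shell and $s_-=-\infty$ otherwise. For the slab and the shell, we let
$u=g(c)$ be the minimum of $U$ and we extend $g$ by
$$
g(s)=u\cos\frac{s-c}2\quad\mbox{on }[c,c+\pi],\qquad g=0\quad\mbox{on }[c+\pi,\infty),
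$$
and by a constant for $s<s_-$. For the ball we set $u=0$, and no extension will be needed.
We then define
$$
\omega=2(g'^2+g^2)-2u^2\chi_{\{s>0\}},\qquad
\alpha=1-\eta-\int_I\omega,\quad\beta=\int_Is\,\omega,\quad\gamma=-\int_Is^2\omega .
$$
Note that $\omega\geq2g'^2$ on $I$, that $\omega=-\frac32u^2\sin^2\frac{s-c}2$ on
$(c,c+\pi)$, and that $\omega=-2u^2$ beyond. For the shell, these objects carry an index
$i\in\{1,2\}$ which we often omit, and we set $R_0=R_1-c_1=R_2+c_2$. The following lemma is
an explicit computation, which is given in the appendix.

\begin{lemma}\label{lem:profile}
(i) For all models, $0\leq\omega\lesssim e^{-|s|}$ on $I$, and
$g'\to-\frac12e^{-|s|}$, $\omega\to e^{-2|s|}$ pointwise. In particular
$\gamma\to-\frac12$.

(ii) For the slab and the shell, $u^2=(1+o(1))e^{-d}$ and $c=\frac d2+o(1)$. Uniformly on
$(0,c)$, we have $g=(1+o(1))u\cosh(c-s)$ and $g'=-(1+o(1))u\sinh(c-s)$.

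(iii) For the slab, $2u^2=\lambda$, $\alpha=0$ and $\beta=-u^2c^2$. For the ball,
$\beta=(\frac32+o(1))\kappa$.

(iv) For the shell, the number $\beta_*=R_0^2\kappa_i(\alpha_i+\kappa_i\beta_i)$ does not
depend on $i$. It satisfies $|\beta_*|\lesssim u^2d^2$ and
$\beta_i-\beta_*=(\frac32+o(1))\kappa_i$.
\end{lemma}

We will compare $E$ with a model in three situations:
\begin{itemize}
\item[(S)] The model is the slab. No assumption is made on $E$.
\item[(B)] The model is the ball with $4\pi R^2=P$, and $\Sigma$ is connected.
\item[(V)] The model is $S_m$, with $\lambda m\geq1$, and $E=C_1\setminus\overline C_2$ with
$\overline C_2\subset C_1$. The surfaces $\Sigma_i=\pa C_i$ are topological spheres,
$\frac14\int_{\Sigma_i}H^2\leq7\pi$ and $\dist(\Sigma_1,\Sigma_2)\to\infty$. The profile $g_i$
is used on $\Sigma_i$.
\end{itemize}
In each case we set $\At=A-\kappa\,\mathrm{Id}$ and $\Ht=H-2\kappa$.

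To almost every point $y$ we assign a foot $x\in\Sigma$, with $y=x-s\nu(x)$. It is the
nearest point of $\Sigma$, except when $y\in E$ in case (V). There, it is the nearest point
of $\Sigma_i$, where $i$ maximizes $g_i(\dist(y,\Sigma_i))$ (in case of a tie, $i$ minimizes
$\dist(y,\Sigma_i)-c_i$). By Lemma \ref{lem:profile}-(ii), this index satisfies
\begin{equation}\label{eq:foot}
\dist(y,\Sigma_i)\leq\dist(y,\Sigma)+o(1).
\end{equation}
We denote by $T(x)$ the set of those $s$ for which $x-s\nu(x)$ has foot $x$, and we define
$$
v(y)=\chi_{\{s<0\}}+g(s),\qquad z=U-v .
$$
The function $v$ is Lipschitz, $|\na v|=|g'(s)|$ a.e., and $z\in H^1$. In case (B) we have
$T(x)\subset I$, by the isoperimetric inequality. The deviation of the length of the
normals from its ideal value $c$ is measured by
$$
\Sur(x)=\int_{(c/2,c)\setminus T(x)}\omega\,j_+\,ds+\int_{T(x)\cap(c,\infty)}|\omega|\,j\,ds\geq0 .
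$$

\begin{proposition}\label{prop:alt}
We have
\begin{equation}\label{eq:alt}
\E(E)+2u^2m=\int_\Sigma b\,d\sigma+2\|z\|_{H^1}^2,\qquad
b(x)=1-\eta-\int_{T(x)}\omega j\,ds .
\end{equation}
If $a\geq0$ and $(-a,a)\subset T(x)$, then
\begin{equation}\label{eq:b}
b(x)\geq\alpha+\beta H+\gamma\det A+\Sur(x)-Ce^{-a/2}|\Ao|^2
-\int_{T(x)\cap(-\infty,s_-)}\omega j\,ds .
\end{equation}
The last term is only present on $\Sigma_2$ in case (V). For the ball or the shell itself,
\eqref{eq:alt} holds with $z=0$ and $b=\alpha+\beta H+\gamma\det A$.
\end{proposition}
\begin{proof}
Let $D(w)=\int|\na w|^2+(w-1+\chi_E)^2$. Testing the equation for $\phi_E$ with $\phi_E$
gives $\J(E)=D(U)$, as observed in \cite{MW2}. Since $U$ minimizes $D$, we get
$\J(E)=D(v)-\|z\|_{H^1}^2$, and \eqref{eq:alt} follows by computing $D(v)$ and $m$ in
normal coordinates. Next,
$$
b=\alpha+\beta H+\gamma\det A+\int_{I\setminus T}\omega j-\int_{T\setminus I}\omega j .
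$$
On $I\setminus T$ we have $|s|\geq a$ and $0\leq\omega\lesssim e^{-|s|}$, while
\eqref{eq:j} gives $j\geq j_+-\frac{s^2}2|\Ao|^2$. This proves \eqref{eq:b}.
\end{proof}

\section{The potential near the interface}\label{sec:layer}
Let $L\to\infty$ be such that $|\kappa|L\to0$ and $L\leq d/4$. We denote by $\|z\|_{in}$ and
$\|z\|_{out}$ the $H^1$ norms of $z$ on $\{\dist(\cdot,\Sigma)<L\}$ and on its complement,
and we set
$$
N^2=\|\At\|^2+\|z\|_{in}^2,\qquad
\zeta(x)=\min\left\{1,\;L^{-1}\dist(x,\{\mbox{points which are not $4L$-flat}\})\right\}.
$$

\begin{proposition}\label{prop:layer}
Assume that $\int_\Sigma\zeta\geq P/2$ in case (S), and that $\zeta\equiv1$ in cases (B)
and (V). Then
\begin{equation}\label{eq:trace}
\|z-\Ht/4\|_{L^2(\Sigma)}=o(N)
\end{equation}
and
\begin{equation}\label{eq:38}
2\int_\Sigma\zeta^2\int_{-L}^L\left(|\pa_sz|^2+z^2\right)j\,ds\,d\sigma
\geq\frac38\int_\Sigma\zeta^2\Ht^2-o(N^2).
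\end{equation}
\end{proposition}
\begin{proof}
On $\{\zeta>0\}\times(-L,L)$ the normal coordinates are smooth, the foot of $x-s\nu(x)$ is
$x$, and the Euclidean metric is $1+o(1)$ times the product metric. The profile solves
$g''-\frac{2\kappa}{1-\kappa s}g'=g$ away from $s=0$, and $v$ is $C^1$ across $\Sigma$. Hence
$$
-\Delta z+z=\Big(\frac{\pa_sj}j+\frac{2\kappa}{1-\kappa s}\Big)g'
=-\big(\Ht+o(1)|\At|\big)g'
$$
in this region. Let $\psi(s)$ be a cutoff function supported in $(-L,L)$, equal to $1$ on
$(-L/2,L/2)$, with $|\psi'|\lesssim1/L$, and let $Z=\psi z$. We denote by $(\cdot,\cdot)_1$
and $|\cdot|_1$ the scalar product and the norm of $H^1(\R)$ in the variable $s$. Testing
the equation with $\psi f$, where $f$ is a multiple of $\zeta$, we find
\begin{equation}\label{eq:weak}
\int_\Sigma(Z,f)_1+\int_\Sigma\int_\R\na_xZ\cdot\na_xf
=\frac12\int_\Sigma\int_\R\Ht e^{-|s|}f+o(N)\|f\|_{H^1(\Sigma\times\R)} .
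\end{equation}
We introduce $p(s)=(1+|s|)e^{-|s|}$, which solves $-p''+p=2e^{-|s|}$, and the average
$\bar z(x)=\int_\R Ze^{-|s|}ds$. We have
$$
(Z,e^{-|s|})_1=2z(x),\qquad (Z,p)_1=2\bar z,\qquad |p|_1^2=2\int_\R pe^{-|s|}=3,
$$
and the $H^1$ norm of $\bar z$ on $\{\zeta>0\}$ is $O(N)$. We use \eqref{eq:weak} three
times, recalling that $|\na\zeta|\leq 1/L$.

By \eqref{eq:EL}, we have $z=(1-\eta)\Ht/4+k$ on $\Sigma$ for some constant $k$. With
$f=\zeta e^{-|s|}$ we get $k\int\zeta=o(N\sqrt P)$, which is \eqref{eq:trace}. In case (V)
there is one constant for each $\Sigma_i$, and we argue on each of them separately.

Next we take $f=\zeta^2\bar ze^{-|s|}$. By \eqref{eq:trace}, the first term on the left of
\eqref{eq:weak} and the first term on the right cancel up to $o(N^2)$. We are left with
$\int_\Sigma\zeta^2|\na\bar z|^2=o(N^2)$.

Finally we take $f=\zeta^2(Z-\frac23\bar zp)$, which satisfies $\int_\R e^{-|s|}f=0$ and
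$(p,f)_1=0$. This gives
$$
\int_\Sigma\zeta^2\big|Z-\tfrac23\bar zp\big|_1^2+\int_\Sigma\int_\R\zeta^2|\na_xZ|^2
=\frac23\int_\Sigma\int_\R\zeta^2p\,\na_xZ\cdot\na\bar z+o(N^2)=o(N^2).
$$
Taking the trace at $s=0$, we see that $\|\zeta(\frac23\bar z-\Ht/4)\|=o(N)$. Therefore
$2\int\zeta^2|Z|_1^2=\frac38\int\zeta^2\Ht^2+o(N^2)$, and \eqref{eq:38} follows.
\end{proof}

When $\zeta\equiv1$, we can absorb $\|z\|_{in}$ in \eqref{eq:38} to get
\begin{equation}\label{eq:38bis}
2\|z\|_{in}^2\geq\frac38\|\Ht\|^2-o(\|\At\|^2).
\end{equation}

\section{The two faces of a membrane}\label{sec:faces}
In this section we are in case (S) or (V), with the convention $R_0=\infty$ in case (S). We
set
$$
W=\|z\|_{out}^2+\int_\Sigma\Sur+u\|\At\|^2,\qquad Y=m-\int_\Sigma\int_0^cj\,ds\,d\sigma .
$$

\begin{proposition}\label{prop:faces}
We have
\begin{equation}\label{eq:faces}
\int_\Sigma(H-2c\det A)=\frac{2Y}{R_0^2}+O(d^{-3}u^{-2}W),\qquad
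|Y|\lesssim u^{-1}\sqrt{PW}+u^{-2}W .
\end{equation}
\end{proposition}

We will repeatedly use the fact that $u$ and $|\kappa|$ are smaller than any negative power
of $d$. Before giving the proof, we describe $\Sigma$ away from the set
$\Sigma^\sharp=\{|A|\geq d^{-10}\}$. Since $A$ is Lipschitz, each point of $\Sigma^\sharp$
is the center of a small disk on which $\int|\At|^2\gtrsim d^{-40}$. A covering argument
gives
\begin{equation}\label{eq:irr}
\sigma\big(\{\dist(\cdot,\Sigma^\sharp)\leq4d^5\}\big)\lesssim d^{55}\|\At\|^2 .
\end{equation}

We call $x\in\Sigma$ \emph{regular} if $\dist(x,\Sigma^\sharp)\geq d^5$. Each sheet of $\Sigma$
which passes within $3d^2$ of such a point stays within $O(1)$ of a plane over a distance
$d^5/2$. Since the sheets do not cross, they are all graphs of slope $O(d^{-3})$ over
$T_x\Sigma$. We also have $j(x,s)=1+o(1)$ for $|s|\leq d^2$.

We call a regular point \emph{thin} if its inner normal leaves $E$ after a length
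$\ell(x)\leq d^2$. In that case two sheets pass near $x$, and with $r=d^3$ we have
\begin{equation}\label{eq:two}
\sigma(\Sigma\cap B_r(x))\geq(2\pi-o(1))r^2,\qquad r|H|=o(1)\mbox{ in }B_r(x).
\end{equation}
In case (V), these two sheets cannot belong to the same $\Sigma_i$, since \eqref{eq:LY}
would give $\frac14\int_{\Sigma_i}H^2\geq8\pi-o(1)$.

For $y\in E$, let $h(y)=\dist(y,\Sigma)-c$ in case (S) and
$h(y)=\min_i(\dist(y,\Sigma_i)-c_i)$ in case (V). Let $(0,\tau(x))$ be the maximal interval
on which $h(x-s\nu(x))=s-c$. These segments cover almost every point of $E$ once, so
\begin{equation}\label{eq:Y}
Y=\int_\Sigma\int_c^{\tau}j\,ds\,d\sigma .
\end{equation}
If $x$ is thin, then $\tau=\ell/2+o(1)$, and by \eqref{eq:foot} the set
$T(x)\cap(0,\infty)$ contains $(0,\tau-o(1))$ and is contained in $(0,\tau+o(1))$. If $x$
is regular and not thin, then $\tau\geq d^2/3$ and $(0,d^2/3)\subset T(x)$.

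\begin{proof}[Proof of Proposition \ref{prop:faces}]
We fix a small constant $\theta>0$.
\medskip

\noindent{\bf The middle surface.} Let $\M$ be the set of the end points
$y=x-\tau(x)\nu(x)$ such that $\dist(y,\Sigma^\sharp)>2d^5$ and $|h(y)|<\theta$. Near such a
point, $h=\min(h_+,h_-)$, where $h_\pm$ are the shifted distances to two almost parallel
sheets. Hence $\M=\{h_+=h_-\}$ is a $C^3$ surface, and each of its points has two feet on
$\Sigma$. The maps from $\M$ to the feet are almost isometries, and we use them to view
functions on $\M$ as functions on $\Sigma$. In particular $h=\tau-c$ at the feet.

If $n$ is a normal to $\M$, we have $\na h_\pm=\na_\M h\pm\sqrt{1-|\na_\M h|^2}\,n$, with
$|\na_\M h|\lesssim d^{-3}$. For each of the two feet,
\begin{equation}\label{eq:jac}
j(x,\tau)\,d\sigma=\sqrt{1-|\na_\M h|^2}\,d\sigma_\M,\qquad
\Delta h_\pm=\frac{\pa_sj}{j}(x,\tau)=-\frac{H-2\tau\det A}{j(x,\tau)} .
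\end{equation}
We take the tangential divergence of $\na h_++\na h_-=2\na_\M h$. Since
$\na^2h_\pm\na h_\pm=0$ and $|\na^2h_\pm|\lesssim d^{-10}$, we obtain
\begin{equation}\label{eq:lap}
2\Delta_\M h=\Delta h_++\Delta h_-+O(d^{-10}|\na_\M h|^2).
\end{equation}
If $\At$ vanished at both feet $x_\pm$, the sum $\Delta h_++\Delta h_-$ would be
$\frac2{R_0+h}-\frac2{R_0-h}$. So in general
\begin{equation}\label{eq:sum}
|\Delta h_++\Delta h_-|\lesssim|\At(x_+)|+|\At(x_-)|+|h| .
\end{equation}

Let $0\leq\xi\leq1$ be a cutoff function with compact support in $\M$ and bounded gradient,
equal to $1$ where $|h|\leq\theta/2$ and $\dist(\cdot,\Sigma^\sharp)\geq3d^5$. On $\Sigma$ we
extend it by zero, and we set
$$
a=\sigma(\{\xi<1\}),\qquad Q=\int_\Sigma\xi^2h^2 .
$$
Multiplying \eqref{eq:lap} by $\xi^2h$ and using \eqref{eq:sum}, we find
\begin{equation}\label{eq:gradh}
\int_\M\xi^2|\na_\M h|^2\lesssim Q+\|\At\|^2+a .
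\end{equation}

\noindent{\bf The points where $\xi<1$.} Such a point either belongs to the set in
\eqref{eq:irr}, or is regular with $|\tau-c|\geq\theta/2$. In the second case, Lemma
\ref{lem:profile}-(ii) and the description of $T(x)$ above give
$\Sur(x)\gtrsim u^2(1+(c-\tau)_+)$. We also have $\int_\Sigma\Sur\geq2u^2|\{h>\pi\}|$.
Consequently
\begin{equation}\label{eq:unp}
a+\int_{\{\xi<1\}}\Big|\int_c^\tau j\,ds\Big|\,d\sigma\lesssim u^{-2}W .
\end{equation}

\noindent{\bf The thickness.} Near $h=0$, the function $\Sur$ is only of order $u^2|h|^3$.
We use $z$ to prove that
\begin{equation}\label{eq:Q}
Q\lesssim u^{-2}W .
\end{equation}
Let $\varphi=\xi^2h$, and let $\psi(s)$ increase from $0$ at $s=c-3$ to $1$ at $s=c-2$. We
set $w=\varphi(x)\psi(s)$ for $0<s<\tau(x)$ and $w=0$ elsewhere. This function is continuous
across $\M$, it is supported in $E$ at distance more than $L$ from $\Sigma$, and
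\eqref{eq:gradh} gives $\|w\|_{H^1}^2\lesssim Q+\|\At\|^2+a$. Since $\Delta U=U$ in $E$,
$$
\Big|\int\na v\cdot\na w+vw\Big|\leq\|z\|_{out}\|w\|_{H^1}.
$$
We compute the integral along a normal with $\xi(x)>0$. For $s<c-3|h(x)|$, the shifted
distance to the opposite sheet is positive, so $v=g(s)$. On the rest of the segment, both
shifted distances are $O(|h|)$, so $v=u(1+O(h^2))$ and $|\na v|\lesssim u|h|$. The
contribution of this normal is therefore
$$
\varphi\int_0^c(g'\psi'+g\psi)j\,ds+u\varphi h\big(1+O(\theta^2)+o(1)\big)
+O(uh^2|\na\varphi|).
$$
An integration by parts, using $g'(c)=0$ and the equation for $g$, shows that the first
integral is $O(u|\At|)$. Moreover $\int h^2|\na\varphi|\lesssim d^{-3}Q+a$. If $\theta$ is
small enough, we deduce
$$
uQ\lesssim\big(\|z\|_{out}+u\|\At\|\big)\big(Q+\|\At\|^2+a\big)^{1/2}+ua .
$$
Together with \eqref{eq:unp}, this gives \eqref{eq:Q}. The bound on $Y$ in
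\eqref{eq:faces} now follows from \eqref{eq:Y}, \eqref{eq:unp} and \eqref{eq:Q}.
\medskip

\noindent{\bf The mean curvature.} We write
$$
\int_\Sigma(H-2c\det A)=\int_\Sigma\xi^2(H-2\tau\det A)+2\int_\Sigma\xi^2h\det A
+\int_\Sigma(1-\xi^2)(H-2c\det A).
$$
By \eqref{eq:jac} and \eqref{eq:lap}, the first term is
$$
2\int_\M\na_\M\xi^2\cdot\na_\M h+O\Big(d^{-10}\int_\M\xi^2|\na_\M h|^2\Big)=O(d^{-3}u^{-2}W).
$$
In the second term we use $\det A=R_0^{-2}j(x,c)+O(|\At|)$ and
$j(x,c)h=\int_c^\tau j+O(h^2)$. By \eqref{eq:Y} and \eqref{eq:unp}, this term is
$$
2R_0^{-2}Y+O\big(\|\At\|Q^{1/2}+R_0^{-2}u^{-2}W\big),
$$
and $\|\At\|Q^{1/2}\lesssim u^{-3/2}W$. By \eqref{eq:irr}, the third term is
$O(d^{-10}a+d^{56}\|\At\|^2)$. This completes the proof.
\end{proof}

\section{The topology of the minimizers}\label{sec:top}
We now take the slab as a model and prove:

\begin{proposition}\label{prop:top}
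Up to a subsequence, one of the following holds:
\begin{itemize}
\item[(i)] $\Sigma$ is a topological sphere and $\eta P\to0$.
\item[(ii)] $E$ is as in (V), and $P\lesssim m/d$.
\end{itemize}
In both cases $\|\Ao\|\to0$ and, for each fixed $R$, all the points of $\Sigma$ are
eventually $R$-flat.
\end{proposition}

Proposition \ref{prop:layer} does not apply where the curvature is large. There we use a
one-dimensional inequality. Given a weight $j>0$ on an open interval containing $0$, we
denote by $\Capa$ the supremum, over the compact subintervals containing $0$, of
$\min\{\int(f'^2+f^2)j\,;\,f(0)=1\}$.

\begin{lemma}\label{lem:1d}
Let $A$ be a symmetric $2\times2$ matrix with $|H|\leq2$, and assume that the polynomial
$j$ in \eqref{eq:j} is positive on $(-\tau_-,\tau_+)$, where $0<\tau_\pm\leq\infty$. Then
$$
1-\int_{-\tau_-}^{\tau_+}e^{-2|s|}j\,ds+\frac{H^2}8\Capa>0,
$$
unless $A=0$ and $\tau_-=\tau_+=\infty$.
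\end{lemma}
\begin{proof}
Changing $s$ into $-s$ if necessary, we have $j=1+2ks+s^2\det A$ with $0\leq k\leq1$ and
$\det A\leq k^2$. The case $k=0$ is clear, so let $k>0$. Let $(0,s_0)$ be the largest
subinterval of $(0,\tau_+)$ on which $j\geq1$, and let $x=e^{-2s_0}$. Then
$\Capa>\tanh s_0=1-\frac{2x}{1+x}$. Since $\int_\R e^{-2|s|}(1+ks)^2=1+k^2/2$, it is enough
to check that
$$
\int_0^\infty e^{-2s}\big[(1+ks)^2-j\chi_{\{s<\tau_+\}}\big]ds\geq\frac{k^2x}{1+x}.
$$
If $\det A\geq0$, then $s_0=\tau_+$ and the integral is at least
$x(\frac12+\frac k2)\geq k^2x$. If $\det A<0$, the bracket is at least
$k^2s^2+2ks\chi_{\{s>s_0\}}$. The integral is then at least
$\frac{k^2}4+\frac{kx}2\geq\frac{k^2}4(1+x)\geq\frac{k^2x}{1+x}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:top}]
We are in case (S), so $\At=A$ and $T(x)=(-\tau_-,\tau_+)$. We have $\zeta=1$ at the
$10L$-flat points. By Lemma \ref{lem:reg}-(ii), Proposition \ref{prop:layer} thus applies
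whenever $L\to\infty$ slowly enough.
\medskip

\noindent{\bf A pointwise bound.} Let
$$
q(x)=b(x)-\beta H-\Sur(x)+\frac{H^2}8\Capa(x),
$$
where $\Capa(x)$ is computed with the weight $j(x,\cdot)$ on $T(x)\cap(-L,L)$. Fix
$\theta>0$. We claim that $q$ is eventually bounded below by a positive constant (depending
on $\theta$) on the set where $|A|\geq\theta^2$ or $\min\tau_\pm\leq1/\theta$. Indeed, take
any sequence of such points along which $A$ and $\tau_\pm$ converge. By Lemmas
\ref{lem:reg} and \ref{lem:profile}, $\liminf q$ is at least the quantity in Lemma
\ref{lem:1d}, which is positive.

At the other points $\Capa\geq\frac32$ if $\theta$ is small, and \eqref{eq:b} gives
$$
q\geq\gamma\det A+\frac3{16}H^2-Ce^{-1/(2\theta)}|\Ao|^2 .
$$
Since $\gamma\to-\frac12$ and $\det A=\frac14H^2-\frac12|\Ao|^2$, we conclude that
$q\gtrsim|A|^2$ everywhere.

We also note that for fixed $R$ there is $\theta_R>0$ such that eventually
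\begin{equation}\label{eq:bad}
\int_{\Sigma\cap B_{10R}(x)}(1-\zeta^2)q\geq\theta_R\qquad\mbox{if $x$ is not $R$-flat.}
\end{equation}
Indeed $\zeta\to0$ in this ball. If the integral tended to zero, $\Sigma$ would converge in
$C^2$, inside the ball, to a union of disjoint planar pieces. Since $x$ is not $R$-flat, two
of them would meet $\overline B_R(x)$. But then $\min\tau_\pm\leq2R$ on a disk of fixed size
around $x$, and $q$ is bounded below there.
\medskip

\noindent{\bf The lower bound.} Let $X=\E(E)+\lambda m-\beta\int_\Sigma H$ and
$$
\mathcal D=\frac14\int_\Sigma\zeta^2\big(H^2+|\Ao|^2\big)+\int_\Sigma(1-\zeta^2)q
+\int_\Sigma\Sur+2\|z\|_{out}^2 .
$$
Note that $\mathcal D\gtrsim\|A\|^2+W$. In \eqref{eq:alt}, we write $\|z\|_{in}^2$ in normal
coordinates, drop the tangential derivatives, and split $\Sigma$ with the weights $\zeta^2$
and $1-\zeta^2$. For the first part we use \eqref{eq:b} with $a=L$, \eqref{eq:38} and the
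identity $\frac38H^2-\frac12\det A=\frac14(H^2+|\Ao|^2)$. For the second part we bound the
integral of $(|\pa_sz|^2+z^2)j$ below by $\Capa(x)z(x)^2$, and we use \eqref{eq:trace} and
$\Capa\lesssim1$. This gives $X\geq\mathcal D-o(N^2)$.

Furthermore, \eqref{eq:alt} and \eqref{eq:b} with $a=0$ give $N^2\leq X/2+C\|A\|^2$. Hence
$X\geq(1-o(1))\mathcal D$. Finally, since $|\beta|\lesssim u^2d^2$, Proposition
\ref{prop:faces} yields $\beta\int_\Sigma H=o(\mathcal D)$. In view of \eqref{eq:upper}, we
have proved that
\begin{equation}\label{eq:D}
\mathc D\leq\min\{4\pi+\lambda m,\;8\pi\}+o(1).
\end{equation}
In particular $\|A\|\lesssim1$. By \eqref{eq:bad}, the area of the points which are not
$R$-flat stays bounded for each fixed $R$.

By Lemma \ref{lem:reg}-(ii), we can choose $r_1\to\infty$ such that $\Sigma$ has an
$r_1$-flat point. Replacing $L$ by a sequence which grows more slowly, we can then assume
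that
\begin{equation}\label{eq:slow}
\sigma(\{\zeta<1\})=o(\min(r_1,d)).
\end{equation}
We set $k=2$ if $\Sigma$ has a thin point and $k=1$ otherwise. Up to a subsequence, $k$ is
constant. By \eqref{eq:LY}, \eqref{eq:slow} and, if $k=2$, \eqref{eq:two}, we have
\begin{equation}\label{eq:4pik}
\frac14\int_\Sigma\zeta^2H^2\geq4\pi k-o(1).
\end{equation}

\noindent{\bf The volume term when $k=1$.} In this case $\tau\geq d^2/3$ at all regular
points, so \eqref{eq:irr} gives $P\lesssim m/d^2+d^{55}$. Hence
$\eta P\lesssim\lambda m/d+o(1)$. On the other hand, \eqref{eq:upper} and \eqref{eq:pos}
give $\lambda m\leq C+\eta P$. It follows that $\lambda m$ is bounded and that $\eta P\to0$.
The points of $E$ within distance $d$ of $\Sigma$ have volume $O(dP+d^3\|A\|^2)$, which is
$o(1/\lambda)$. Therefore
\begin{equation}\label{eq:thick}
\int_\Sigma\Sur\geq\lambda m-o(1).
\end{equation}

\noindent{\bf Conclusion.} We compare \eqref{eq:D} with \eqref{eq:4pik} and, if $k=1$, with
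\eqref{eq:thick}. In both cases we obtain
$$
\int_\Sigma(1-\zeta^2)q\to0,\qquad \|\Ao\|\to0,\qquad \frac14\int_\Sigma H^2\to4\pi k .
$$
By \eqref{eq:bad}, all points are eventually $R$-flat. Each component $\Gamma$ of $\Sigma$
satisfies $4\pi\leq\frac14\int_\Gamma H^2=2\pi\chi(\Gamma)+o(1)$, where $\chi$ is the Euler
characteristic. Thus $\Sigma$ consists of exactly $k$ topological spheres, each with
$\frac14\int H^2\to4\pi$. If $k=1$, this is (i).

If $k=2$, \eqref{eq:LY} shows that the two sheets at a thin point belong to different
spheres. They are joined by a segment in $E$, so the two spheres bound the same component of
$E$ and are nested. Their distance tends to infinity by flatness, and \eqref{eq:D} gives
$\lambda m\geq4\pi-o(1)$. We are thus in case (V). Finally, the regular points with
$\tau\leq d/4$ satisfy $\Sur\gtrsim e^{-d/2}$, so their area is $O(e^{d/2})$. The other
regular points have area at most $5m/d$. By \eqref{eq:irr} and since $m\gtrsim e^d$, we get
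$P\lesssim m/d$.
\end{proof}

\section{The exact shape - Proof of Theorem \ref{thm:main}}\label{sec:proof}
The theorem is a consequence of the following proposition:

\begin{proposition}\label{prop:exact}
Far enough in the sequence, $E$ is a translate of $B^m$ in case (i) of Proposition
\ref{prop:top}, and a translate of $S_m$ in case (ii).
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The sequence of parameters and the generalized minimizers were arbitrary. Propositions
\ref{prop:top} and \ref{prop:exact} therefore provide $t_0$ and $m_0$ such that, for
$2<t<t_0$ and $m\geq m_0$, every generalized minimizer is a translate of $B^m$ or, if
$\lambda m\geq1$, of $S_m$. In particular minimizers exist, and every minimizer is one of
these two sets. Lemma \ref{lem:shell} decides between them. It also gives the asymptotic
formulas, since $4\pi/\lambda=2\pi(1+d)/\eta$ and $\G=\frac t2\E$.
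\end{proof}

In the proof of the proposition, we choose $L\to\infty$ so slowly that $\zeta\equiv1$ and
$|\kappa|L\to0$. We will use the identity
\begin{equation}\label{eq:34}
\frac38\Ht^2-\frac32\det\At=\frac34|\Ao|^2 .
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:exact} - the ball]
We are in case (B), so $P(B_R)=P$, and $\int_\Sigma\det A=4\pi$. We apply Proposition
\ref{prop:alt} to $E$ and to $B_R$, and we use \eqref{eq:38bis}:
$$
\E(E)-\E(B_R)\geq\beta\Big(\int_\Sigma H-8\pi R\Big)+\frac38\|\Ht\|^2-o(\|\At\|^2).
$$
By \eqref{eq:GB} and Lemma \ref{lem:profile}-(iii), the first term is
$-(\frac32+o(1))\int\det\At$. Since $\|\At\|\lesssim\|\Ao\|$ by Theorem \ref{thm:DM},
\eqref{eq:34} gives $\E(E)-\E(B_R)\geq\frac12\|\Ao\|^2$.

The bracket in \eqref{eq:ball} is increasing in $R$, so the second part of Theorem
\ref{thm:DM} yields
$$
\E(B_R)-\E(B^m)\geq-\eta\big(P-P(B^m)\big)\geq-C\eta P\|\Ao\|^2 .
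$$
As $\eta P\to0$ and $\E(E)\leq\E(B^m)$, we conclude that $\Ao=0$, so $E$ is a ball.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:exact} - the shell]
We are in case (V). We set
$$
a_i=\sigma(\Sigma_i)-4\pi R_i^2,\qquad M_i=\int_{\Sigma_i}H-\frac{8\pi}{\kappa_i},\qquad
D_i=\int_{\Sigma_i}\det\At,\qquad y_i=\frac{a_i}{4\pi R_i^2}.
$$
Since $P\lesssim m/d$, the vector $y=(y_1,y_2)$ stays in a fixed square $[-1,C]^2$.

The last term in \eqref{eq:b} has integral $2\phi_{S_m}(0)^2$ times the volume of
$\{x\in C_2\,;\,\dist(x,\Sigma_2)>R_2\}$. By the Brunn--Minkowski and isoperimetric
inequalities, this volume is $O(R_2^3|y_2|^3)$. As $\phi_{S_m}(0)\lesssim R_2e^{-R_2}$, this
term is $o(|y|^2)$. Applying Proposition \ref{prop:alt} to $E$ and to $S_m$, which have the
same volume, and using \eqref{eq:38bis}, we get
\begin{equation}\label{eq:diff}
\E(E)-\E(S_m)\geq\sum_i(\alpha_ia_i+\beta_iM_i)+\frac38\|\Ht\|^2+2\|z\|_{out}^2
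+\int_\Sigma\Sur-o\big(\|\At\|^2+|y|^2\big).
\end{equation}

\noindent{\bf The linear terms.} By the Gauss--Bonnet theorem and since
$c_1+c_2=R_1-R_2$,
\begin{equation}\label{eq:YM}
\int_\Sigma(H-2c\det A)=M_1+M_2,\qquad Y=-\sum_i\Big(c_ia_i-\frac{c_i^2}2M_i\Big).
\end{equation}
Formula \eqref{eq:GB} reads $M_i=\kappa_ia_i-D_i/\kappa_i$, and
$R_0^2=(\kappa_i^{-1}-c_i)^2$. Substituting, we find
$$
M_1+M_2-\frac{2Y}{R_0^2}
=\sum_i\left[\frac{a_i}{\kappa_iR_0^2}-\Big(1-\frac{c_i^2}{R_0^2}\Big)\frac{D_i}{\kappa_i}\right].
$$
The definition of $\beta_*$ in Lemma \ref{lem:profile}-(iv) then gives the exact identity
$$
\sum_i(\alpha_ia_i+\beta_iM_i)=\beta_*\Big(M_1+M_2-\frac{2Y}{R_0^2}\Big)
-\sum_i\Big(\beta_i-\beta_*+\frac{\beta_*c_i^2}{R_0^2}\Big)\frac{D_i}{\kappa_i}.
$$
By Proposition \ref{prop:faces} and Lemma \ref{lem:profile}-(iv), the right hand side is
$O(W/d)-\frac32(D_1+D_2)+o(\|\At\|^2)$. Using \eqref{eq:34}, inequality \eqref{eq:diff}
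becomes
\begin{equation}\label{eq:diff2}
0\geq\E(E)-\E(S_m)\geq\frac34\|\Ao\|^2+\frac12W-o\big(\|\At\|^2+|y|^2\big).
\end{equation}

\noindent{\bf The radii.} It remains to control $y$. We apply Theorem \ref{thm:DM} and
\eqref{eq:GB} to each $\Sigma_i$, with the radius $R_i\sqrt{1+y_i}$ given by its area. This
yields
$$
\|\At\|\lesssim\|\Ao\|+|y|,\qquad |M_i|\lesssim R_i\big(|y|+\|\Ao\|^2\big),\qquad
|C_i|=|B_{R_i}|\big[(1+y_i)^{3/2}+O(\|\Ao\|^2)\big].
$$
Since $|C_1|-|C_2|=|B_{R_1}|-|B_{R_2}|$ and $R_2/R_1\to1$, we deduce
$$
\big|(1+y_1)^{3/2}-(1+y_2)^{3/2}\big|\lesssim\|\Ao\|^2+o(|y|).
$$
Since $4\pi R_i^2c_i=(\frac12+o(1))m$, the formula for $Y$ in \eqref{eq:YM} gives
$$
|y_1+y_2|\lesssim\frac{|Y|}m+\|\Ao\|^2+o(|y|).
$$
The sum of these two left hand sides is $\gtrsim|y|$ on $[-1,C]^2$. Moreover $u^2m\gtrsim1$
and $P\lesssim m$, so Proposition \ref{prop:faces} gives $|Y|/m\lesssim\sqrt W+W$. Recalling
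that $y$ is bounded, we conclude that
$$
\|\At\|^2+|y|^2\lesssim\|\Ao\|^2+W .
$$

The error in \eqref{eq:diff2} can therefore be absorbed, and we find $W=0$. In particular
$\At=0$, so $C_i$ is a ball of radius $R_i$. Finally, $1-\phi_{C_1}$ is strictly radially
increasing, so the last term in \eqref{eq:nested} is minimal only when the two balls are
concentric. Thus $E$ is a translate of $S_m$.
\end{proof}

\appendix

\section{The radial profiles}
We prove Lemma \ref{lem:profile}. Part (i) follows from the explicit potentials.

For a slab of any thickness $2c_0$, we have $u=e^{-c_0}$, $g=u\cosh(c_0-s)$ for $s>0$ and
$g=-\frac12(1-u^2)e^s$ for $s<0$. Hence $\omega$ is equal to $4u^2\sinh^2(c_0-s)$ and to
$(1-u^2)^2e^{2s}$ respectively. The corresponding coefficients are
$$
\alpha_0=u^2(1+2c_0)-\eta,\qquad \beta_0=-u^2c_0^2 .
$$
When $c_0=d/2$, \eqref{eq:d} gives all the assertions concerning the slab.

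In the shell, $U=\frac12(1+o(1))(e^{r-R_1}+e^{R_2-r})$ and $r^2U'$ is increasing. This gives
(ii), the estimate on $g'$ being obtained by integrating the equation from $s=c$.

For the ball and the shell, we set $\varrho=1-\kappa s$. Away from $s=0$ we have
$(\varrho g)''=\varrho g$. At $s=0$, $g$ jumps by $1$ and $g'$ is continuous. Hence, for some
constant $\upsilon$,
\begin{equation}\label{eq:g}
\varrho g=\frac{1+\kappa}2e^{-s}+\upsilon e^s\quad(s>0),\qquad
\varrho g=\Big(\upsilon-\frac{1-\kappa}2\Big)e^s\quad(s<0).
\end{equation}
Here and below we omit terms of order $e^{-1/(4|\kappa|)}$, which come from the center of the
spheres and from the range $|s|>1/(2|\kappa|)$. They are smaller than all the errors that we
keep.

For the ball, $\upsilon$ is such a term. For the shell, the conditions $g(c)=u$ and
$g'(c)=0$ give
$$
ue^c=\frac{1+\kappa}{1+\kappa-\kappa c},\qquad
2\upsilon=u^2\,\frac{(1-\kappa c)^2-\kappa^2}{1+\kappa}.
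$$
With $c_0=\ln(1/u)$, we get $c=(1+\kappa)c_0+O(\kappa^2d^2)$ and
$2\upsilon=u^2(1+O(|\kappa|d))$.

When $\upsilon=u=0$, \eqref{eq:g} gives
$\omega=e^{-2|s|}\big[1+\kappa(1+2|s|)\operatorname{sgn}s+O(\kappa^2(1+s^2))\big]$, and so
$\beta=\frac32\kappa+O(\kappa^2)$. This settles the case of the ball. For the shell, we
compare with the slab which has the same value of $u$. The terms of $\omega$ which contain
$\upsilon$ differ from their value at $\kappa=0$ by $O(|\kappa|u^2d)$ on $(0,c)$ and by
$O(|\kappa|u^2d\,e^{s})$ for $s<0$, and $c-c_0=O(|\kappa|d)$. We deduce
\begin{equation}\label{eq:beta}
\beta_i=\beta_0+\frac32\kappa_i+O\big(\kappa_i^2+|\kappa_i|u^2d^3\big).
\end{equation}

It remains to compute $\beta_*$. We have
$\big(\varrho^2(g'^2-g^2)\big)'=2\kappa\varrho(g'^2+g^2)$. Integrating over $(s_-,0)$ and
$(0,c)$, we obtain the exact formula
$$
\kappa(\alpha+\kappa\beta)=(1-\eta)\kappa-\big(2g(0^+)-1\big)+u^2 .
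$$
The shell $S_m$ is critical among the shells of volume $m$, so $(1-\eta)H-4U$ takes the same
value on its two boundary spheres. The right hand side is thus independent of $i$, and so is
$\beta_*$. Inserting \eqref{eq:g} in this formula, we find
$$
\alpha_i+\kappa_i\beta_i=-\eta+u^2\Big(1+\frac{2c_i-\kappa_ic_i^2}{1+\kappa_i}\Big)
=\alpha_0+\beta_0\kappa_i+O(\kappa_i^2u^2d^2).
$$
We multiply by $\kappa_i$, subtract the two identities and divide by $\kappa_1-\kappa_2$.
Since $\kappa_1+\kappa_2=O(d\kappa_i^2)$, this gives $\alpha_0=O(\kappa_i^2u^2d^3)$. Finally
$R_0^2\kappa_i^2=1+O(|\kappa_i|d)$, so
$$
\beta_*=\beta_0+O(|\kappa_i|u^2d^3).
$$
Together with \eqref{eq:beta}, this proves (iv). \qed

\begin{thebibliography}{99}

\bibitem{BDT} L.~Bronsard, K.~DeMason and I.~Topaloglu, \emph{The liquid drop model with a
Yukawa potential: existence of minimizers and sharp stability of the ball},
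arXiv:2608.19340.

\bibitem{BMP} L.~Bronsard, B.~Merlet and M.~Pegon, \emph{Symmetry breaking in the liquid
drop model with screened interactions}, arXiv:2510.11893.

\bibitem{CG} O.~Chodosh and M.~Gianocca, \emph{No compromise in the liquid drop model},
arXiv:2608.11517.

\bibitem{DR} S.~Daneri and E.~Runa, \emph{A rigorous approach to pattern formation for
isotropic isoperimetric problems with competing nonlocal interactions}, arXiv:2406.13773.

\bibitem{DM} C.~De~Lellis and S.~M\"uller, \emph{Optimal rigidity estimates for nearly
umbilical surfaces}, J. Differential Geom., 69 (2005).

\bibitem{GMP} M.~Goldman, B.~Merlet and M.~Pegon, \emph{Uniform $C^{1,\alpha}$-regularity
for almost-minimizers of some nonlocal perturbations of the perimeter}, Arch. Ration. Mech.
Anal., 248 (2024).

\bibitem{HK} E.~Heintze and H.~Karcher, \emph{A general comparison theorem with applications
to volume estimates for submanifolds}, Ann. Sci. \'Ecole Norm. Sup., 11 (1978).

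\bibitem{KM} H.~Kn\"upfer and C.~B.~Muratov, \emph{On an isoperimetric problem with a
competing nonlocal term II: The general case}, Comm. Pure Appl. Math., 67 (2014).

\bibitem{KMN} H.~Kn\"upfer, C.~B.~Muratov and M.~Novaga, \emph{Low density phases in a
uniformly charged liquid}, Comm. Math. Phys., 345 (2016).

\bibitem{LY} P.~Li and S.-T.~Yau, \emph{A new conformal invariant and its applications to
the Willmore conjecture and the first eigenvalue of compact surfaces}, Invent. Math., 69
(1982).

\bibitem{LO} J.~Lu and F.~Otto, \emph{Nonexistence of a minimizer for
Thomas--Fermi--Dirac--von Weizs\"acker model}, Comm. Pure Appl. Math., 67 (2014).

\bibitem{LPR} L.~Lussardi, M.~A.~Peletier and M.~R\"oger, \emph{Variational analysis of a
mesoscale model for bilayer membranes}, J. Fixed Point Theory Appl., 15 (2014).

\bibitem{Maggi} F.~Maggi, \emph{Sets of finite perimeter and geometric variational
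problems}, Cambridge University Press, 2012.

\bibitem{MW1} A.~Mellet and Y.~Wu, \emph{An isoperimetric problem with a competing nonlocal
singular term}, Calc. Var. Partial Differential Equations, 60 (2021).

\bibitem{MW2} A.~Mellet and Y.~Wu, \emph{$\Gamma$-convergence of some nonlocal perimeters in
bounded subsets of $\R^n$ with general boundary conditions}, arXiv preprint (2022).

\bibitem{MP} B.~Merlet and M.~Pegon, \emph{Large mass rigidity for a liquid drop model in 2D
with kernels of finite moments}, J. \'Ec. polytech. Math., 9 (2022).

\bibitem{MNS} C.~B.~Muratov, M.~Novaga and T.~M.~Simon, \emph{Euler's elastica functional as
a large mass limit of a two-dimensional non-local isoperimetric problem}, Comm. Math. Phys.
(2025).

\bibitem{NP} M.~Novaga and A.~Pratelli, \emph{Minimisers of a general Riesz-type problem},
Nonlinear Anal., 209 (2021).

\bibitem{Pegon} M.~Pegon, \emph{Large mass minimizers for isoperimetric problems with
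integrable nonlocal potentials}, Nonlinear Anal., 211 (2021).

\bibitem{PR} M.~A.~Peletier and M.~R\"oger, \emph{Partial localization, lipid bilayers, and
the elastica functional}, Arch. Ration. Mech. Anal., 193 (2009).

\bibitem{Reg} D.~Reggiani, \emph{Global minimality of lamellae for isotropic Ohta--Kawasaki
and Yukawa energies}, arXiv:2610.08485.

\bibitem{RS} M.~R\"oger and R.~Sch\"atzle, \emph{Control of the isoperimetric deficit by the
Willmore deficit}, Analysis (Munich), 32 (2012).

\bibitem{Simon} L.~Simon, \emph{Existence of surfaces minimizing the Willmore functional},
Comm. Anal. Geom., 1 (1993).

\end{thebibliography}

\end{document}
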